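\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[colorlinks,citecolor=blue,linkcolor=red!60!black]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newenvironment{wrapper}
{\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20,innertopmargin=8pt,innerbottommargin=8pt]}
{\end{mdframed}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\opton}{\mathrm{OPT}_{\mathrm{on}}}
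\newcommand{\LP}{\mathrm{LP}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\hF}{\widehat{F}}

\title{Philosopher Inequalities Beyond $3/4$ for Online Bayesian Matching,\\ via Caps and Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well polynomial-time algorithms can approximate the optimal online policy for edge-weighted stochastic bipartite matching. Such guarantees are known as \emph{philosopher inequalities}. The best previous ratio is $0.678$, due to Braverman, Derakhshan, Pollner, Saberi and Wajc (SODA'25).

We give a $0.754$-approximation for arbitrary independent arrival distributions. This exceeds $3/4$, a ratio that no online algorithm can beat against the offline optimum even for vertex weights. Our guarantee is relative to the standard LP relaxation of the online optimum. We also show that no online policy can guarantee $0.808$ times the value of this LP, improving the previous bound of $1-1/(2e)\approx0.816$. When online nodes have degree at most two, our two bounds are $0.8$ and $0.812$.

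Our algorithm caps the probability of each match and ranks offline nodes by weight minus a precomputed price. Its analysis rests on a comparison inequality for submodular functions. If a capped policy matches every node at most $c$ times as often as its caps would, then its set of free nodes is as good as a mixture: a product distribution with probability $c$, and \emph{all} offline nodes with probability $1-c$.
\end{abstract}

\section{Introduction}

In \emph{online stochastic bipartite matching}, a set of offline nodes is known in advance, and online nodes arrive one at a time in a known order. Each online node draws its vector of edge weights independently from its own known distribution. Upon seeing these weights, an algorithm either matches the node to a free offline node or gives it up. Decisions are final, and the goal is to maximize the expected weight of the matching.

The classical benchmark for this problem is the offline optimum, or ``prophet.'' Against it, the optimal ratio is $1/2$ \cite{KS78,FGL15,EFGT20}. If weights depend only on the offline node, then ratios of $0.666$ \cite{TWW22} and $0.69$ \cite{CHS24} are known, and no algorithm can beat $3/4$ \cite{TWW22}.

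Papadimitriou, Pollner, Saberi and Wajc \cite{PPSW21} proposed comparing instead with the optimal \emph{online} policy, or ``philosopher,'' whose expected value we denote by $\opton$. They showed that approximating $\opton$ within some constant is $\mathsf{PSPACE}$-hard, and gave a polynomial-time $0.51$-approximation. The ratio was raised to $0.526$ \cite{SW21}, then to $1-1/e$ \cite{BDM22} and $0.652$ \cite{NSW25}. To our knowledge, the current record is due to Braverman, Derakhshan, Pollner, Saberi and Wajc \cite{BDPSW25}, who obtained $0.678$ in general and $0.685$ for vertex-weighted Bernoulli instances.

All of these algorithms round the same linear program, \eqref{LP} below. Its \emph{integrality gap} is the infimum over instances of $\opton$ divided by the LP value. The gap limits every analysis that compares with this LP. It is known to be at most $1-1/(2e)\approx0.816$, by the full version of \cite{PPSW21} (see \cite[Section~5.1.2]{NSW25}). Finding a rounding that matches the gap is an open problem \cite{PSW25}.

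\subsection{Our Contributions}

Our main result closes more than half of the distance between $0.678$ and $0.816$.

\begin{wrapper}
\begin{thm}\label{intro:main}
(See Theorem~\ref{thm:main}) Edge-weighted online stochastic bipartite matching admits a polynomial-time online algorithm whose expected weight is at least $0.754$ times the value of \eqref{LP}, and hence at least $0.754\cdot\opton$.
\end{thm}
\end{wrapper}

The theorem holds for general (non-Bernoulli) distributions, and its proof needs no computer assistance. It also improves the best known ratios for the vertex-weighted problem. There, it shows that efficient algorithms do strictly better against the philosopher than any algorithm can do against the prophet. For small degrees we obtain more.

\begin{wrapper}
\begin{thm}\label{intro:degree}
(See Theorem~\ref{thm:degree}) Fix $\Delta$. If every online node always has at most $\Delta$ edges of positive weight, then a ratio of $1/\big(1+(1-1/\Delta)^{\Delta}\big)$ relative to \eqref{LP} is achievable in polynomial time. This is $4/5$ for $\Delta=2$ and $27/35>0.771$ for $\Delta=3$.
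\end{thm}
\end{wrapper}

We complement these results with a better upper bound on the integrality gap.

\begin{wrapper}
\begin{thm}\label{intro:gap}
(See Theorem~\ref{thm:gap}) The integrality gap of \eqref{LP} is less than $0.808$ on instances with three offline nodes, and less than $0.812$ on instances with two.
\end{thm}
\end{wrapper}

Thus the gap lies in $[0.754,\,0.808]$, and in $[0.8,\,0.812]$ for degree two. We do not determine its exact value in either case.

Finally, our analysis applies to the online rounding of fractional matchings, a problem introduced in \cite{NSW25}. In Appendix~\ref{app:odrs} we show that every edge can be matched with probability at least $0.754$ times its fractional value, with no knowledge of future arrivals. The best previous ratio we know of is $0.68$ \cite{HLRV26}. For this last result we make no claim about running time.

\subsection{Further Related Work}

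The online benchmark has also been studied for unknown arrival orders \cite{STW25}, for combinatorial valuations \cite{STW26} and for divisible items \cite{OSS26}. For two-stage edge-weighted matching, \cite{PSW25} obtain a ratio of $2\sqrt2-2\approx0.828$, which matches the integrality gap of their LP. For unweighted matching with i.i.d.\ arrivals, computing the online optimum is $\mathsf{APX}$-hard \cite{TY26}, and the optimal ratio against the prophet was recently determined \cite{DFM26}.

We build on several earlier ideas. Bounding the conditional probability of each match, so as to compare the free nodes with a product distribution, is due to \cite{BDM22}. Rescaling early edges down and late edges up is due to \cite{NSW25}. The expression $\E[\min(1,X)]$ is central in \cite{BDPSW25}, and our tail bound (Lemma~\ref{lem:tail}) combines their ``independent coin'' bound with a variant of their convexity argument. Comparing distributions through submodular test functions is standard; see, e.g., \cite{QS22}. Our prices extend the continuation values of single-item dynamic programs, which were used for matching in \cite{AHL12}. Our gap instances resemble those for multi-unit prophet inequalities \cite{JMZ22}. The main new ingredients are the comparison inequality of Lemma~\ref{lem:compare} and the prices derived from it.

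\section{Preliminaries and Technical Overview}\label{sec:prelims}

\paragraph{Problem definition.}
The offline nodes are $[n]$ and the online nodes are the times $t\in[T]$. Independently of all other nodes, $t$ has \emph{type} $j$ with probability $p_{j,t}>0$, where $\sum_j p_{j,t}=1$. Matching $t$ to $i$ then earns $w_{i,j,t}\ge0$. The input lists all types explicitly, with rational probabilities and weights. A node that may fail to arrive has an all-zero type. The \emph{degree} of a type is its number of positive weights. We write $F_t\subseteq[n]$ for the set of nodes that are free just before time $t$, and $a^+:=\max(a,0)$.

\paragraph{The LP relaxation.}
We use the following relaxation \cite{TT22,PPSW21}, in which $z_{i,t}:=1-\sum_{t'<t}\sum_j x_{i,j,t'}$.
\begin{align}
\max\quad & \LP(x):=\sum_{i,j,t} w_{i,j,t}\cdot x_{i,j,t} \tag{LP-OPTon}\label{LP}\\
\text{s.t.}\quad & \sum_i x_{i,j,t}\le p_{j,t} && \text{for all } j,t, \label{eq:online}\\
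& 0\le x_{i,j,t}\le p_{j,t}\cdot z_{i,t} && \text{for all } i,j,t. \label{eq:offline}
\end{align}
Let $x_{i,t}:=\sum_j x_{i,j,t}$. Summing \eqref{eq:offline} over $j$ gives $x_{i,t}\le z_{i,t}$, so $z_{i,t}\in[0,1]$ for all $i,t$.

\begin{prop}[\cite{TT22,PPSW21}]\label{prop:LP}
The value of \eqref{LP} is at least $\opton$.
\end{prop}
\begin{proof}
Let $x_{i,j,t}$ be the probability that $t$ has type $j$ and the optimal policy matches it to $i$. Then $\LP(x)=\opton$, and \eqref{eq:online} is clear. Node $i$ is free before time $t$ with probability $z_{i,t}$, independently of the type of $t$. This gives \eqref{eq:offline}.
\end{proof}

\paragraph{Caps and the reference process.}
\emph{Caps} are numbers $r_{i,j,t}\in[0,1]$. A policy \emph{respects} the caps if, given any history and given that $t$ has type $j$, it matches $t$ to $i$ with probability at most $r_{i,j,t}$. Define
\[
r_{i,t}:=\sum_j p_{j,t}\cdot r_{i,j,t},\qquad h_{i,t}:=\prod_{t'<t}(1-r_{i,t'}).
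\]
Let $B_{i,t}\sim\Ber(r_{i,t})$ be mutually independent coins, independent of everything else. The \emph{reference process} removes $i$ at time $t$ whenever $B_{i,t}=1$. Its set of free nodes,
\[
\hF_t:=\{i : B_{i,t'}=0 \text{ for all } t'<t\},
\]
contains each $i$ independently with probability $h_{i,t}$. Note that
\begin{equation}\label{eq:h}
\sum_{t'<t} r_{i,t'}\,h_{i,t'}=1-h_{i,t}.
\end{equation}

\subsection{Technical overview}

Consider the caps $r_{i,j,t}=x_{i,j,t}/(p_{j,t}z_{i,t})$, for which $h_{i,t}=z_{i,t}$. The analysis of \cite{BDM22} shows, in essence, that the free set of a capped policy is at least as useful as $\hF_t$. An online node that sees $\hF_t$ may still go unmatched with probability about $1/e$, which gives the ratio $1-1/e$. This analysis charges each offline node its full cap, even when the online node is matched elsewhere. The algorithm of \cite{BDPSW25} for Bernoulli arrivals actually discards such nodes, in order to maintain negative dependence.

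\paragraph{Crediting unused caps.}
A policy that matches each edge with probability $\alpha x_{i,j,t}$ leaves every node free with probability at least $1-\alpha$. The difficulty in using this surplus is that we have little control over how it is correlated across nodes. We show that the worst case is that it all occurs at once. Precisely, suppose that the policy matches each node at each time at most $c$ times as often as the reference process removes it. Then every monotone submodular function $\psi$ satisfies
\begin{equation}\label{eq:mixture}
\E[\psi(F_t)]\ \ge\ (1-c)\cdot\psi([n])+c\cdot\E[\psi(\hF_t)].
\end{equation}
With the caps above we can take $c=\alpha$. The loss of $1/e$ is now incurred only with probability $\alpha$, so we can afford any $\alpha\le1-\alpha/e$. This already gives the ratio $e/(e+1)\approx0.731$.

\paragraph{From marginals to prices.}
Enforcing prescribed marginals directly would require information about the distribution of $F_t$. We avoid this. Inequality \eqref{eq:mixture} follows from a bound that is \emph{linear} in the matching probabilities, with explicit coefficients. We charge these coefficients as prices, and the unknown matching probabilities cancel.

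\paragraph{Rescaling.}
The loss of $1/e$ arises from many late edges with small values of $z_{i,t}$. As in \cite{NSW25}, we therefore raise the caps of late edges and lower those of early edges, here according to a continuous profile. This brings the ratio to $0.754$.

\section{The Algorithm}\label{sec:algo}

In this section the caps are arbitrary. We choose them in Sections~\ref{sec:degree} and~\ref{sec:main}.

\paragraph{A single step.}
If $t$ has type $j$ and the free set is $F$, then the vectors of matching probabilities that respect the caps form the polytope
\[
P_{j,t}(F):=\Big\{m\in\R_{\ge0}^n \;:\; \sum_i m_i\le1,\quad m_i\le r_{i,j,t}\text{ for } i\in F,\quad m_i=0\text{ for } i\notin F\Big\}.
\]
For $v\in\R^n$, let $\phi_{j,t}(v;F):=\max\{\langle v,m\rangle : m\in P_{j,t}(F)\}$. The \emph{greedy fill} scans the nodes $i\in F$ with $v_i>0$ in decreasing order of $v_i$. It makes each $m_i$ as large as possible subject to $m_i\le r_{i,j,t}$ and to a total of at most one.

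\begin{fact}\label{fact:greedy}
The greedy fill attains $\phi_{j,t}(v;F)$, and
\begin{equation}\label{eq:integral}
\phi_{j,t}(v;F)=\int_0^\infty \min\Big(1,\sum_{i\in F:\,v_i>\tau} r_{i,j,t}\Big)\,d\tau .
\end{equation}
In particular, $\phi_{j,t}(v;\cdot)$ is monotone and submodular.
\end{fact}
\begin{proof}
Every $m\in P_{j,t}(F)$ satisfies $\langle v,m\rangle\le\int_0^\infty\sum_{i:v_i>\tau}m_i\,d\tau$, and this integrand is at most the one in \eqref{eq:integral}. The greedy fill makes both inequalities tight. The integrand in \eqref{eq:integral} is a non-decreasing concave function of a non-negative additive function of $F$, so it is monotone and submodular.
\end{proof}

\paragraph{Prices.}
Order the coins $B_{i,t}$ by time, breaking ties by node index. For $t<s$, let $A^s_{i,t}$ be the set of nodes that survive all the coins that come after $B_{i,t}$ and before time $s$:
\[
A^s_{i,t}:=\{k : B_{k,t'}=0\text{ for all } t<t'<s\}\setminus\{k>i : B_{k,t}=1\}.
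\]
For a set function $\psi$, define the expected marginal value
\begin{equation}\label{eq:D}
D^s_{i,t}(\psi):=\E\big[\psi(A^s_{i,t})-\psi(A^s_{i,t}\setminus\{i\})\big].
\end{equation}
Informally, this is the harm done at time $s$ by removing $i$ at time $t$, if no node has been removed earlier. We define prices $\pi_{i,t}$ and set functions $\Phi_t$ for $t=T,T-1,\dots,1$, by
\begin{align}
\delta_{i,t}&:=\sum_{s>t}D^s_{i,t}(\Phi_s), &
\pi_{i,t}&:=\delta_{i,t}+\sum_{t'>t}r_{i,t'}\,\delta_{i,t'}, \label{eq:prices}\\
v_{j,t}&:=(w_{i,j,t}-\pi_{i,t})_{i\in[n]}, &
\Phi_t(F)&:=\sum_j p_{j,t}\cdot\phi_{j,t}(v_{j,t};F). \label{eq:Phi}
\end{align}
The prices at time $t$ depend only on the functions $\Phi_s$ with $s>t$, so the recursion is well defined. By Fact~\ref{fact:greedy}, each $\Phi_t$ is monotone and submodular. Hence all $\delta_{i,t}$ and $\pi_{i,t}$ are non-negative.

\begin{algorithm}[H]
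\caption{Capped Pricing}\label{alg}
\begin{algorithmic}[1]
\Statex \textbf{Input:} caps $r_{i,j,t}\in[0,1]$
\State Compute the prices $\pi_{i,t}$ by \eqref{eq:prices} and \eqref{eq:Phi}
\State $\calM\gets\emptyset$
\For{$t=1,\dots,T$}
\State Observe the type $j$ of $t$
\State Let $m\in P_{j,t}(F_t)$ be the greedy fill for $v_{j,t}$
\State Draw at most one node, choosing each $i$ with probability $m_i$
\State If some $i$ is drawn, add $(i,t)$ to $\calM$
\EndFor
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg} respects the caps, and it never discards a node. The next lemma is proved by a routine dynamic program in Appendix~\ref{app:time}.

\begin{lem}\label{lem:time}
Suppose the caps are rational. Algorithm~\ref{alg} runs in time polynomial in the size of the instance and the caps in either of the following cases:
\begin{enumerate}[label=(\roman*),nosep]
\item all caps are multiples of $1/K$, for a polynomially bounded integer $K$;
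\item each pair $(j,t)$ has $O(1)$ nonzero caps.
\end{enumerate}
\end{lem}

\section{Comparison Bounds: Lower Bounding \texorpdfstring{$\E[\psi(F_t)]$}{E[psi(F)]}}\label{sec:compare}

Given a policy, let $\mu_{i,t}$ be the probability that it matches $i$ at time $t$. Let $Y_{i,t}:=\sum_{t'<t}\mu_{i,t'}=\Pr[i\notin F_t]$.

\subsection{The comparison inequality}

\begin{lem}\label{lem:compare}
Let $\psi:2^{[n]}\to\R$ be submodular and let $s\in[T]$. Then
\begin{equation}\label{eq:ref}
\psi([n])-\E[\psi(\hF_s)]=\sum_{t<s}\sum_i r_{i,t}\cdot D^s_{i,t}(\psi),
\end{equation}
and every policy that respects the caps satisfies
\begin{equation}\label{eq:real}
\psi([n])-\E[\psi(F_s)]\le\sum_{t<s}\sum_i\big(\mu_{i,t}+r_{i,t}Y_{i,t}\big)\cdot D^s_{i,t}(\psi).
\end{equation}
\end{lem}

\begin{proof}
We interpolate between the two processes, by following the policy until time $t$ and the coins afterwards. We drop $s$ and $\psi$ from the notation. For $t\le s$, let
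\[
A_t:=\{k : B_{k,t'}=0\text{ for all } t\le t'<s\},\qquad \Psi_t(F):=\E[\psi(F\cap A_t)].
\]
Thus $\Psi_s=\psi$ and $\Psi_1([n])=\E[\psi(\hF_s)]$. For $t<s$ and a fixed set $F$, let
\[
\partial_{i,t}(F):=\E\big[\psi(F\cap A_{i,t})-\psi\big((F\cap A_{i,t})\setminus\{i\}\big)\big].
\]
Note that $\partial_{i,t}([n])=D_{i,t}$, and that $\partial_{i,t}(F)=0$ if $i\notin F$.

Extend the definition of $A_{i,t}$ to $i=0$, so that $A_{n,t}=A_{t+1}$ and $A_{0,t}=A_t$. The set $A_{i-1,t}$ equals $A_{i,t}\setminus\{i\}$ if $B_{i,t}=1$, and equals $A_{i,t}$ otherwise. Moreover, $B_{i,t}$ is independent of $A_{i,t}$. Telescoping over $i$ gives
\begin{equation}\label{eq:telescope}
\Psi_{t+1}(F)-\Psi_t(F)=\sum_{i\in F}r_{i,t}\cdot\partial_{i,t}(F).
\end{equation}
Taking $F=[n]$ and summing over $t<s$ proves \eqref{eq:ref}.

Next, we claim that every $i\in F$ satisfies
\begin{equation}\label{eq:submod}
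\partial_{i,t}(F)\ge\Psi_{t+1}(F)-\Psi_{t+1}(F\setminus\{i\})
\qquad\text{and}\qquad
\partial_{i,t}(F)\ge D_{i,t}.
\end{equation}
The three quantities here are the expected losses from deleting $i$ from the sets $F\cap A_{i,t}$, $F\cap A_{t+1}$ and $A_{i,t}$. For each outcome of the coins, $i$ lies either in all three sets or in none of them. The first set is contained in the other two. So \eqref{eq:submod} follows from submodularity.

Now condition on a history $\mathcal H$ of the policy before time $t$, with $F_t=F$. Let $m_i$ be the conditional probability that $i$ is matched at time $t$. The type of $t$ is independent of $\mathcal H$, so $m_i\le r_{i,t}$. At most one node is matched at time $t$, and therefore
\begin{align*}
\E[\Psi_{t+1}(F_{t+1})\mid\mathcal H]
&=\Psi_{t+1}(F)-\sum_{i\in F}m_i\cdot\big(\Psi_{t+1}(F)-\Psi_{t+1}(F\setminus\{i\})\big)\\
&\ge\Psi_t(F)+\sum_{i\in F}(r_{i,t}-m_i)\cdot\partial_{i,t}(F) && \text{by \eqref{eq:telescope} and \eqref{eq:submod}}\\
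&\ge\Psi_t(F)+\sum_{i\in F}(r_{i,t}-m_i)\cdot D_{i,t} && \text{by \eqref{eq:submod} and } m_i\le r_{i,t}.
\end{align*}
The numbers $D_{i,t}$ do not depend on $\mathcal H$. Averaging over $\mathcal H$ and summing over $t<s$, we obtain
\[
\E[\psi(F_s)]-\E[\psi(\hF_s)]\ge\sum_{t<s}\sum_i\big(r_{i,t}(1-Y_{i,t})-\mu_{i,t}\big)\cdot D_{i,t}.
\]
Subtracting this from \eqref{eq:ref} gives \eqref{eq:real}.
\end{proof}

This yields inequality \eqref{eq:mixture} from the overview.

\begin{cor}\label{cor:mixture}
Suppose a policy respects the caps, and $\mu_{i,t}\le c\cdot r_{i,t}h_{i,t}$ for all $i$ and all $t<s$. Then every monotone submodular $\psi$ satisfies $\E[\psi(F_s)]\ge(1-c)\,\psi([n])+c\,\E[\psi(\hF_s)]$.
\end{cor}
\begin{proof}
By \eqref{eq:h}, $Y_{i,t}\le c(1-h_{i,t})$, and so $\mu_{i,t}+r_{i,t}Y_{i,t}\le c\cdot r_{i,t}$. By monotonicity, $D^s_{i,t}(\psi)\ge0$. Hence the right-hand side of \eqref{eq:real} is at most $c$ times that of \eqref{eq:ref}.
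\end{proof}

\subsection{The value of the algorithm}

The prices are chosen so that they cancel the right-hand side of \eqref{eq:real}.

\begin{lem}\label{lem:value}
For any caps and any $c\in[0,1]$, Algorithm~\ref{alg} satisfies
\[
\E[w(\calM)]\ \ge\ \sum_t\Phi_t([n])
\ =\ \sum_t\Big((1-c)\,\Phi_t([n])+c\,\E[\Phi_t(\hF_t)]\Big)+c\sum_{i,t}r_{i,t}\,h_{i,t}\,\pi_{i,t}.
\]
\end{lem}
\begin{proof}
By \eqref{eq:prices} and a change in the order of summation, any numbers $a_{i,t}$ satisfy
\begin{equation}\label{eq:swap}
\sum_{i,t}a_{i,t}\,\pi_{i,t}=\sum_{i,t}\Big(a_{i,t}+r_{i,t}\sum_{t'<t}a_{i,t'}\Big)\delta_{i,t}.
\end{equation}
Given $F_t$ and the type $j$, the expected weight gained at time $t$ is $\phi_{j,t}(v_{j,t};F_t)+\sum_i m_i\pi_{i,t}$. Hence
\begin{align*}
\E[w(\calM)]&=\sum_s\E[\Phi_s(F_s)]+\sum_{i,t}\mu_{i,t}\,\pi_{i,t}\\
&\ge\sum_s\Phi_s([n])-\sum_{i,t}(\mu_{i,t}+r_{i,t}Y_{i,t})\,\delta_{i,t}+\sum_{i,t}\mu_{i,t}\,\pi_{i,t} && \text{by \eqref{eq:real} with }\psi=\Phi_s\\
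&=\sum_s\Phi_s([n]) && \text{by \eqref{eq:swap} with } a_{i,t}=\mu_{i,t}.
\end{align*}
For the equality in the lemma, apply \eqref{eq:swap} with $a_{i,t}=r_{i,t}h_{i,t}$. By \eqref{eq:h} and then \eqref{eq:ref},
\[
\sum_{i,t}r_{i,t}\,h_{i,t}\,\pi_{i,t}=\sum_{i,t}r_{i,t}\,\delta_{i,t}=\sum_s\Big(\Phi_s([n])-\E[\Phi_s(\hF_s)]\Big).\qedhere
\]
\end{proof}

\subsection{Reducing to local conditions}

The bound of Lemma~\ref{lem:value} involves only product distributions. It lets us reduce the approximation ratio to two conditions on the caps, neither of which involves the weights.

\begin{Def}\label{def:good}
Let $x$ be feasible for \eqref{LP}. Caps are \emph{$\alpha$-good} for $x$ if there is a $c\in[0,1]$ such that, for all $j$ and $t$:
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $c\cdot r_{i,j,t}\,h_{i,t}\ge\alpha\cdot x_{i,j,t}/p_{j,t}$ for every $i$;
\item\label{G2} for every $S\subseteq[n]$,
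\[
(1-c)\cdot\min\Big(1,\sum_{i\in S}r_{i,j,t}\Big)+c\cdot\E\Big[\min\Big(1,\sum_{i\in S\cap\hF_t}r_{i,j,t}\Big)\Big]\ \ge\ \alpha\sum_{i\in S}\frac{x_{i,j,t}}{p_{j,t}}.
\]
\end{enumerate}
\end{Def}

Applying \ref{G2} to the sets $S=\{i:v_i>\tau\}$ and integrating over $\tau\ge0$ as in \eqref{eq:integral}, we find that every $v\in\R^n$ satisfies
\begin{equation}\label{eq:local}
(1-c)\,\phi_{j,t}(v;[n])+c\,\E[\phi_{j,t}(v;\hF_t)]\ \ge\ \alpha\sum_i v_i^+\cdot\frac{x_{i,j,t}}{p_{j,t}}.
\end{equation}

\begin{lem}\label{lem:good}
If the caps are $\alpha$-good for $x$, then Algorithm~\ref{alg} satisfies $\E[w(\calM)]\ge\alpha\cdot\LP(x)$.
\end{lem}
\begin{proof}
We use Lemma~\ref{lem:value} with the $c$ of Definition~\ref{def:good}. We bound the first sum by \eqref{eq:local} with $v=v_{j,t}$, and the second by \ref{G1} and $\pi_{i,t}\ge0$. This gives
\[
\E[w(\calM)]\ge\alpha\sum_{i,j,t}(w_{i,j,t}-\pi_{i,t})^+\,x_{i,j,t}+\alpha\sum_{i,j,t}\pi_{i,t}\,x_{i,j,t}\ge\alpha\cdot\LP(x).\qedhere
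\]
\end{proof}

To verify \ref{G2}, we will use the independent coin bound of \cite{BDPSW25}, which we need only for independent variables.

\begin{fact}\label{fact:coin}
If $X_i\sim\Ber(h_i)$ are independent and $a_i\in[0,1]$, then $\E\big[(1-\sum_i a_iX_i)^+\big]\le\prod_i(1-a_ih_i)$.
\end{fact}
\begin{proof}
The inequality $(1-\sum_i a_iX_i)^+\le\prod_i(1-a_iX_i)$ holds pointwise. Take expectations.
\end{proof}

\section{The Bounded-Degree Algorithm}\label{sec:degree}

We first analyze the unscaled caps.

\begin{thm}\label{thm:degree}
Fix $\Delta\ge1$, and let $L_\Delta:=(1-1/\Delta)^\Delta$. On instances whose types have degree at most $\Delta$, there is a polynomial-time online algorithm whose expected weight is at least $1/(1+L_\Delta)$ times the value of \eqref{LP}.
\end{thm}
\begin{proof}
Let $x$ be an optimal solution. We may assume that $x$ vanishes on edges of weight zero, since decreasing coordinates preserves feasibility. Set $r_{i,j,t}:=x_{i,j,t}/(p_{j,t}z_{i,t})$, or $0$ if $z_{i,t}=0$. These caps lie in $[0,1]$ by \eqref{eq:offline}, and induction on $t$ gives $h_{i,t}=z_{i,t}$. We show that they are $\alpha$-good with $c=\alpha=1/(1+L_\Delta)$.

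Condition \ref{G1} holds with equality. For \ref{G2}, fix $j,t,S$. Let $u_i:=x_{i,j,t}/p_{j,t}$ and $\sigma:=\sum_{i\in S}u_i$, so that $\sigma\le1$ by \eqref{eq:online}. Since $r_{i,j,t}\ge u_i$, the first minimum in \ref{G2} is at least $\sigma$. At most $\Delta$ of the $u_i$ are nonzero. So by Fact~\ref{fact:coin}, the AM-GM inequality and concavity in $\sigma$,
\[
\E\Big[\min\Big(1,\sum_{i\in S\cap\hF_t}r_{i,j,t}\Big)\Big]\ge1-\prod_{i\in S}(1-u_i)\ge1-\Big(1-\frac{\sigma}{\Delta}\Big)^{\Delta}\ge(1-L_\Delta)\,\sigma .
\]
The left-hand side of \ref{G2} is thus at least $(1-cL_\Delta)\sigma=\alpha\sigma$. Lemmas~\ref{lem:good} and~\ref{lem:time}(ii) complete the proof.
\end{proof}

Since $L_\Delta\le1/e$, the same caps achieve the ratio $e/(e+1)$ for arbitrary degrees. We now improve this by rescaling.

\section{The General Algorithm}\label{sec:main}

\subsection{Rescaling the caps}

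We use the constants and the profile
\[
\kappa:=0.952,\qquad\lambda:=1.2,\qquad f(z):=\max\Big(\kappa,\ \lambda-\frac{\lambda^2z}{2}+\frac{\lambda^3z^2}{6}\Big)\quad\text{for } z\in[0,1].
\]

\begin{fact}\label{fact:f}
The function $f$ has the following properties.
\begin{enumerate}[label=(F\arabic*),nosep]
\item\label{F1} It is non-increasing, and $f(1)=\kappa$.
\item\label{F2} $\int_0^1f(z)\,dz\le1-10^{-4}$.
\item\label{F3} $1-zf(z)\le e^{-\lambda z}$ for all $z\in[0,1]$.
\end{enumerate}
\end{fact}
\begin{proof}
The quadratic $q(z)=1.2-0.72z+0.288z^2$ in the definition of $f$ is decreasing on $[0,1]$. It satisfies $q(0.42)<0.9485<\kappa<q(0.4)=0.95808$. This gives \ref{F1}, and also
\[
\int_0^1f\le\int_0^{0.4}q+0.02\cdot q(0.4)+0.58\cdot\kappa=0.428544+0.0191616+0.55216=0.9998656 .
\]
Property \ref{F3} follows from $1-a+a^2/2-a^3/6\le e^{-a}$, with $a=\lambda z$.
\end{proof}

The next definition allows the caps to be rounded up slightly, which we need only for the running time.

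\begin{Def}\label{def:scaled}
Let $x$ be feasible for \eqref{LP}, and let $K:=10^4\cdot T$. Caps are \emph{scaled} if they are chosen, for $t=1,\dots,T$ in turn, so that
\[
\rho_{i,j,t}\le r_{i,j,t}\le\min\Big(1,\ \rho_{i,j,t}+\frac1K\Big),
\qquad\text{where}\qquad
\rho_{i,j,t}:=\frac{f(z_{i,t})\cdot x_{i,j,t}}{p_{j,t}\cdot h_{i,t}}.
\]
\end{Def}

Here $h_{i,t}$ depends only on the caps before time $t$. The following lemma shows that the construction never gets stuck.

\begin{lem}\label{lem:welldefined}
At every step of this construction, $h_{i,t}>0$ and $h_{i,t}\ge z_{i,t}f(z_{i,t})$. Consequently, $\rho_{i,j,t}\le1$.
\end{lem}
\begin{proof}
We show by induction on $t$ that
\[
h_{i,t}\ge\int_0^{z_{i,t}}f(z)\,dz+\frac{T-t+1}{K}.
\]
This implies the first two claims by \ref{F1}, and then the third by \eqref{eq:offline}. The case $t=1$ is \ref{F2}. For the inductive step, recall that $x_{i,t}=z_{i,t}-z_{i,t+1}$. Since $f$ is non-increasing and $h_{i,t}\le1$,
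\[
h_{i,t}-h_{i,t+1}=h_{i,t}\,r_{i,t}\le f(z_{i,t})\,x_{i,t}+\frac1K\le\int_{z_{i,t+1}}^{z_{i,t}}f(z)\,dz+\frac1K.\qedhere
\]
\end{proof}

\subsection{A tail expectation bound}

Let
\[
L:=\frac{\kappa}{\lambda}\cdot e^{\lambda/\kappa-1-\lambda}.
\]

\begin{lem}\label{lem:tail}
For $i$ in a finite index set, let $0\le u_i\le z_i\le1$, and let $h_i\in(0,1]$ satisfy $h_i\ge z_if(z_i)$. Let $X_i\sim\Ber(h_i)$ be independent, and suppose that $\sigma:=\sum_iu_i\le1$. Then $X:=\sum_i\frac{f(z_i)u_i}{h_i}X_i$ satisfies
\[
\E[(1-X)^+]\le L+\kappa\,(1-\sigma).
\]
\end{lem}
\begin{proof}
Add an index with $z=h=1$ and $u=1-\sigma$. As $f(1)=\kappa$, this index satisfies the hypotheses and increases $X$ by the constant $\kappa(1-\sigma)$. So $(1-X)^+$ decreases by at most this amount. It therefore suffices to treat the case $\sigma=1$.

Fix all $z_i$ and $h_i$. The quantity $\E[(1-X)^+]$ is convex in $u$. Its maximum over the polytope $\{u: 0\le u_i\le z_i,\ \sum_iu_i=1\}$ is thus attained at a vertex. At a vertex, there is an index $k$ such that $u_i\in\{0,z_i\}$ for all $i\ne k$. The coefficients $f(z_i)u_i/h_i$ lie in $[0,1]$, so Fact~\ref{fact:coin} gives
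\[
\E[(1-X)^+]\le\prod_i\big(1-f(z_i)u_i\big),
\]
and all the factors are non-negative. For $i\ne k$, the factor is at most $e^{-\lambda u_i}$, by \ref{F3}. For $i=k$, it is at most $1-\kappa u_k$. Using $a\le e^{a-1}$ with $a=\lambda/\kappa-\lambda u_k$, we conclude that
\[
\E[(1-X)^+]\le(1-\kappa u_k)\,e^{-\lambda(1-u_k)}
\le\frac\kappa\lambda\cdot e^{\lambda/\kappa-\lambda u_k-1}\cdot e^{-\lambda(1-u_k)}=L.\qedhere
\]
\end{proof}

\subsection{Analysis}

\begin{lem}\label{lem:scaledgood}
Scaled caps are $\alpha$-good for $\alpha:=\kappa/(\kappa+L)>0.754$.
\end{lem}
\begin{proof}
We have $\lambda/\kappa<1.2606$, and so $e^{\lambda/\kappa-1-\lambda}<e^{-0.9394}<0.391$. Hence
\[
\alpha=\frac{\lambda}{\lambda+e^{\lambda/\kappa-1-\lambda}}>\frac{1.2}{1.591}>0.754 .
\]
Let $c:=1/(\kappa+L)$. Then $c\le1$, because $L>\frac{\kappa}{\lambda}e^{-1}>0.29$. Note that
\[
c\kappa=\alpha=1-cL.
\]
Fix $j$ and $t$, and drop them from the notation. Let $u_i:=x_{i,j,t}/p_{j,t}$. Then $r_ih_i\ge f(z_i)u_i\ge\kappa u_i$, which gives \ref{G1}.

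For \ref{G2}, fix $S$, and let $\sigma:=\sum_{i\in S}u_i\le1$. Suppose first that $\sum_{i\in S}r_i\le1$. Then neither minimum truncates its argument, so the left-hand side of \ref{G2} is at least $\sum_{i\in S}r_ih_i\ge\kappa\sigma\ge\alpha\sigma$.

Otherwise, the first minimum equals $1$. By \eqref{eq:offline} and Lemma~\ref{lem:welldefined}, we can apply Lemma~\ref{lem:tail} to $X=\sum_{i\in S\cap\hF_t}\rho_i$. Since $r_i\ge\rho_i$ and $\min(1,X)=1-(1-X)^+$, the left-hand side of \ref{G2} is at least
\[
(1-c)+c\,\big(1-L-\kappa(1-\sigma)\big)=(1-cL)-c\kappa\,(1-\sigma)=\alpha\sigma.\qedhere
\]
\end{proof}

Our main result follows.

\begin{thm}\label{thm:main}
Let $x$ be an optimal solution to \eqref{LP}. Algorithm~\ref{alg} with the caps $r_{i,j,t}=\lceil K\rho_{i,j,t}\rceil/K$ runs in polynomial time and satisfies
\[
\E[w(\calM)]\ge0.754\cdot\LP(x)\ge0.754\cdot\opton .
\]
\end{thm}
\begin{proof}
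By Lemma~\ref{lem:welldefined}, these caps are at most $1$, so they are scaled. The guarantee follows from Lemma~\ref{lem:scaledgood}, Lemma~\ref{lem:good} and Proposition~\ref{prop:LP}. The LP has polynomial size and $f$ is piecewise polynomial with rational coefficients, so the caps can be computed exactly in polynomial time. Lemma~\ref{lem:time}(i) covers the rest of the algorithm.
\end{proof}

\section{The Integrality Gap}\label{sec:gap}

In this section we show that no rounding of \eqref{LP} can do much better, whatever its running time.

\begin{thm}\label{thm:gap}
There is an instance with three offline nodes on which $\opton$ is less than $0.808$ times the value of \eqref{LP}. There is an instance with two offline nodes on which this ratio is less than $0.812$.
\end{thm}
\begin{proof}
In both instances, node $t$ arrives with some probability $p_t$, and then has the same weight $w_t$ to all offline nodes. Let $V_k$ be the optimal value to go with $k$ free nodes, where $V_0=0$. Prepending the node $t$ changes these values simultaneously by
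\begin{equation}\label{eq:dp}
V_k\ \gets\ V_k+p_t\cdot\big(w_t-(V_k-V_{k-1})\big)^+\qquad(k\ge1).
\end{equation}
Let $N$ be a large multiple of $4$, and let $b:=1-1/N$.

\paragraph{Three offline nodes.}
Let $\omega_2:=1-b^N$ and $\omega_3:=\omega_2-b^{7N/4-1}$, which is positive for large $N$. The online nodes are, in order:
\begin{itemize}[nosep]
\item $N/4$ nodes of weight $\omega_3$, then $3N/4$ nodes of weight $\omega_2$, then $N$ nodes of weight $1$, each arriving with probability $1/N$;
\item one node of weight $1$, arriving with probability $1$.
\end{itemize}
Assign the value $p_t/3$ to each edge of each arriving type. Then $z_{i,t}\ge1/3$ for all $t\le T$, so this solution is feasible. Its value is $2+\frac34\omega_2+\frac14\omega_3$.

On the suffix of nodes of weight $1$, it is optimal to match whenever possible. At the start of this suffix we thus have $V_k=\E[\min(k,1+Z)]$, where $Z$ is binomial with parameters $N$ and $1/N$. That is,
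\[
V_1=1,\qquad V_2-V_1=\omega_2,\qquad V_3-V_2=\omega_2-b^{N-1}.
\]
By \eqref{eq:dp}, prepending a node of weight $\omega_2$ leaves $V_1$ and $V_2$ unchanged, and multiplies $\omega_2-(V_3-V_2)$ by $b$. After $3N/4$ such nodes, $V_3-V_2=\omega_3$. The nodes of weight $\omega_3$ then change nothing. Hence $\opton=1+\omega_2+\omega_3$.

As $N\to\infty$, we have $\omega_2\to1-e^{-1}$ and $\omega_3\to1-e^{-1}-e^{-7/4}$. The ratio of $\opton$ to the value of our LP solution tends to
\[
\frac{3-2e^{-1}-e^{-7/4}}{3-e^{-1}-\frac14e^{-7/4}}<\frac{2.0905}{2.5886}<0.808 .
\]

\paragraph{Two offline nodes.}
Let $\omega:=1-b^{3N/4}$. Take $N/4$ nodes of weight $\omega$ and then $3N/4$ nodes of weight $1$, each arriving with probability $1/N$. These are followed by one node of weight $1$ that always arrives. Assigning $p_t/2$ to each edge is feasible and has value $\frac74+\frac14\omega$. At the start of the weight-$1$ suffix, $V_1=1$ and $V_2-V_1=\omega$. The earlier nodes change nothing, so $\opton=1+\omega$. The ratio tends to
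\[
\frac{2-e^{-3/4}}{2-\frac14e^{-3/4}}<\frac{1.5277}{1.8819}<0.812.\qedhere
\]
\end{proof}

\begin{rem}
We know of no instance that is substantially worse than the three-node instance, and we leave open whether an optimized version of it is extremal. One source of slack in our analysis is the second inequality in \eqref{eq:submod}. It values each unused cap as if no node had been matched yet, although the algorithm is rarely in that state.
\end{rem}

\begin{thebibliography}{BDPSW25}
\small

\bibitem[AHL12]{AHL12}
S.~Alaei, M.~Hajiaghayi, and V.~Liaghat.
Online prophet-inequality matching with applications to ad allocation.
In \emph{EC}, 2012.

\bibitem[BDM22]{BDM22}
M.~Braverman, M.~Derakhshan, and A.~Molina Lovett.
Max-weight online stochastic matching: Improved approximations against the online benchmark.
In \emph{EC}, 2022. arXiv:2206.01270.

\bibitem[BDPSW25]{BDPSW25}
M.~Braverman, M.~Derakhshan, T.~Pollner, A.~Saberi, and D.~Wajc.
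New philosopher inequalities for online Bayesian matching, via pivotal sampling.
In \emph{SODA}, 2025. arXiv:2407.15285.

\bibitem[CHS24]{CHS24}
Z.~Chen, Z.~Huang, and E.~Sun.
Stochastic online correlated selection.
In \emph{FOCS}, 2024.

\bibitem[DFM26]{DFM26}
P.~D\"utting, M.~Feldman, and M.~Molina.
Optimal online stochastic matching.
arXiv:2610.19866, 2026.

\bibitem[EFGT20]{EFGT20}
T.~Ezra, M.~Feldman, N.~Gravin, and Z.~G.~Tang.
Online stochastic max-weight matching: Prophet inequality for vertex and edge arrival models.
In \emph{EC}, 2020.

\bibitem[FGL15]{FGL15}
M.~Feldman, N.~Gravin, and B.~Lucier.
Combinatorial auctions via posted prices.
In \emph{SODA}, 2015.

\bibitem[HLRV26]{HLRV26}
D.~G.~Harris, G.~Z.~Li, N.~Raju, and R.~Valieva.
The Dirichlet mechanism for rounding with strong negative correlation, with applications.
arXiv:2605.25078, 2026.

\bibitem[JMZ22]{JMZ22}
J.~Jiang, W.~Ma, and J.~Zhang.
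Tight guarantees for multi-unit prophet inequalities and online stochastic knapsack.
In \emph{SODA}, 2022.

\bibitem[KS78]{KS78}
U.~Krengel and L.~Sucheston.
On semiamarts, amarts, and processes with finite value.
In \emph{Probability on Banach Spaces}, 1978.

\bibitem[NSW25]{NSW25}
J.~Naor, A.~Srinivasan, and D.~Wajc.
Online dependent rounding schemes for bipartite matchings, with applications.
In \emph{SODA}, 2025. arXiv:2301.08680.

\bibitem[OSS26]{OSS26}
T.~Oliveira, M.~Singh, and S.~Singla.
Philosopher and prophet inequalities for divisible items.
arXiv:2607.11742, 2026.

\bibitem[PPSW21]{PPSW21}
C.~Papadimitriou, T.~Pollner, A.~Saberi, and D.~Wajc.
Online stochastic max-weight bipartite matching: Beyond prophet inequalities.
In \emph{EC}, 2021. Full version in \emph{Mathematics of Operations Research}, 2024.

\bibitem[PSW25]{PSW25}
T.~Pollner, A.~Saberi, and A.~Wikum.
Optimal rounding for two-stage bipartite matching.
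arXiv:2510.20153, 2025.

\bibitem[QS22]{QS22}
F.~Qiu and S.~Singla.
Submodular dominance and applications.
In \emph{APPROX}, 2022.

\bibitem[STW25]{STW25}
E.~Sun, Z.~G.~Tang, and Y.~Wang.
Online stochastic matching with unknown arrival order: Beating $0.5$ against the online optimum.
In \emph{STOC}, 2025. arXiv:2503.19456.

\bibitem[STW26]{STW26}
E.~Sun, Z.~G.~Tang, and Y.~Wang.
Combinatorial philosopher inequalities.
In \emph{SODA}, 2026.

\bibitem[SW21]{SW21}
A.~Saberi and D.~Wajc.
The greedy algorithm is not optimal for on-line edge coloring.
In \emph{ICALP}, 2021.

\bibitem[TT22]{TT22}
A.~Torrico and A.~Toriello.
Dynamic relaxations for online bipartite matching.
\emph{INFORMS Journal on Computing}, 2022.

\bibitem[TWW22]{TWW22}
Z.~G.~Tang, H.~Wu, and J.~Wu.
(Fractional) online stochastic matching via fine-grained offline statistics.
In \emph{STOC}, 2022. arXiv:2204.06851.

\bibitem[TY26]{TY26}
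Y.~Teng and Z.~Yang.
Computational hardness of online stochastic matching.
arXiv:2611.23157, 2026.

\end{thebibliography}

\appendix
\section*{APPENDIX}

\section{Deferred Proofs of Section~\ref{sec:algo}: Running Time}\label{app:time}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
Each online step is a sort followed by a single random draw, so it suffices to compute the prices. By \eqref{eq:D}, this requires $O(nT^2)$ expectations of the form $\E[\Phi_s(A)]$, where $A$ is $A^s_{i,t}$ or $A^s_{i,t}\setminus\{i\}$. In both cases the nodes belong to $A$ independently. Each membership probability is either zero or a product of at most $T$ factors $1-r_{k,t'}$.

The integrand in \eqref{eq:integral} changes only at the coordinates of $v$. Hence $\E[\phi_{j,s}(v_{j,s};A)]$ is a linear combination of at most $n$ quantities
\[
\E\Big[\min\Big(1,\sum_{k\in S\cap A}r_{k,j,s}\Big)\Big],
\]
whose coefficients are differences between consecutive sorted values of $v_{j,s}^+$. In case (i), the truncated sum takes values in $\{0,1/K,\dots,1\}$, and we compute its distribution exactly by adding one node at a time. In case (ii), we enumerate all subsets of the nodes with nonzero caps.

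It remains to bound the sizes of the numbers. Let $Q$ be the product of the denominators of all probabilities, weights and caps. It has polynomially many bits. Each of the $T$ steps of the backward recursion multiplies the common denominator of the prices by at most $Q^{O(nT)}$. Also, prices are non-negative, so $0\le\Phi_s\le\max w_{i,j,t}$, and hence every price is at most $T^2\max w_{i,j,t}$. All numbers therefore have polynomially many bits.
\end{proof}

\section{Online Rounding of Fractional Matchings}\label{app:odrs}

Algorithm~\ref{alg} uses future distributions to set its prices. If running time is not a concern, then no knowledge of the future is needed, and the guarantee holds edge by edge.

\begin{thm}\label{thm:odrs}
Let $\alpha>0.754$ be as in Lemma~\ref{lem:scaledgood}. Suppose that a feasible solution $x$ to \eqref{LP} is revealed online, with $(p_{j,t},x_{i,j,t})_{i,j}$ revealed just before time $t$. There is an online policy such that, for all $i,j,t$, the probability that $t$ has type $j$ and is matched to $i$ is exactly $\alpha\cdot x_{i,j,t}$.
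\end{thm}
\begin{proof}
Use the scaled caps $r_{i,j,t}=\rho_{i,j,t}$, which depend only on data revealed by time $t$. They are $\alpha$-good by Lemma~\ref{lem:scaledgood}. Suppose that the policy has been defined before time $s$, respects the caps, and has the required marginals. By \ref{G1}, we have $\mu_{i,t}=\alpha x_{i,t}\le c\cdot r_{i,t}h_{i,t}$ for $t<s$, so Corollary~\ref{cor:mixture} applies.

Fix a type $j$ at time $s$, and let $u:=(x_{i,j,s}/p_{j,s})_{i\in[n]}$. Consider the compact convex set
\[
C:=\big\{\E[m(F_s)] \;:\; m(F)\in P_{j,s}(F)\text{ for every } F\subseteq[n]\big\}.
\]
For every $v\in\R^n$, Corollary~\ref{cor:mixture} and \eqref{eq:local} give
\[
\max_{a\in C}\langle v,a\rangle=\E[\phi_{j,s}(v;F_s)]\ge(1-c)\,\phi_{j,s}(v;[n])+c\,\E[\phi_{j,s}(v;\hF_s)]\ge\langle v,\alpha u\rangle .
\]
So no hyperplane separates $\alpha u$ from $C$, and hence $\alpha u\in C$. When $s$ has type $j$, the policy uses a rule $m(\cdot)$ with $\E[m(F_s)]=\alpha u$. This rule respects the caps. It can be chosen using only $u$, the caps and the distribution of $F_s$, all of which are determined by the data revealed so far. Since the type of $s$ is independent of $F_s$, the marginals at time $s$ are as required.
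\end{proof}

When each online node has a single type, constraints \eqref{eq:online} and \eqref{eq:offline} say exactly that $x$ is a fractional matching. Theorem~\ref{thm:odrs} then gives an online dependent rounding scheme, in the sense of \cite{NSW25}, with rounding ratio $0.754$.

\end{document}
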